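# Completing period maps by nilpotent orbits in every dimension, and the failure of weak fans

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every period map with neat monodromy, on a base of any dimension, extends to a morphism from a smooth projective compactification to a Hausdorff logarithmic manifold whose points are classes of nilpotent orbits. In general this manifold cannot be the Kato–Nakayama–Usui space of a weak fan. No weak fan completes the period map of smooth surfaces of degree d ≥ 5 in P³, on any finite cover. The same failure occurs for three-parameter families.

## 1. Introduction

Let $D\subset\check D$ be a period domain of polarized Hodge structures on a lattice $V$, with group $G$ and Lie algebra $\mathfrak g$. Let $\Phi:S\to\Gamma\backslash D$ be a period map on a smooth connected quasi-projective variety, where $\Gamma\subset G_{\mathbb Z}$ contains the monodromy group. After a finite étale cover of $S$, one can take $\Gamma$ neat.

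### Definitions

A *cone* is a strictly convex rational polyhedral cone. We write $\sigma^\circ$ for its relative interior, $\sigma_{\mathbb R}$ and $\sigma_{\mathbb C}$ for its spans, and $\gamma\sigma$ for $\mathrm{Ad}(\gamma)\sigma$.

A *nilpotent cone* is a cone $\sigma\subset\mathfrak g_{\mathbb R}$ generated by commuting nilpotent elements $N_j$. A pair $(\sigma,F)$ with $F\in\check D$ *generates a nilpotent orbit* if $N_jF^p\subset F^{p-1}$ and $\exp(\sum z_jN_j)F\in D$ whenever all $\operatorname{Im}z_j\gg0$. The nilpotent orbit is then $(\sigma,\exp(\sigma_{\mathbb C})F)$.

Two nilpotent cones are *linked* if their interiors meet and they generate nilpotent orbits with a common $F$. A *weak fan* is a set of nilpotent cones, closed under faces, in which linked cones are equal. Every fan is a weak fan.

A *$\Gamma$-system* is a set $\Sigma$ of nilpotent cones, closed under faces and under $\Gamma$, each generated by logarithms of elements of $\Gamma$. Thus a weak fan is strongly compatible with $\Gamma$ exactly when it is a $\Gamma$-system. Let $D_\Sigma$ be the set of nilpotent orbits with cone in $\Sigma$. Put
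$$\Gamma_\sigma=\Gamma\cap\exp\sigma_{\mathbb R},\qquad X_\sigma=\Gamma_\sigma\backslash D_{\{\text{faces of }\sigma\}}.$$
The $X_\sigma$ are the Kato–Usui charts. As in [KU], we give $\Gamma\backslash D_\Sigma$ the finest topology making all the maps $q_\sigma:X_\sigma\to\Gamma\backslash D_\Sigma$ continuous. If $\Sigma$ is a weak fan and $\Gamma$ is neat, this space is a Hausdorff logarithmic manifold [KU, KNU1].

### Previous results

Beyond curves and Hermitian symmetric domains, the main results on completing $\Phi$ are the following.

* Deng [De1] and Chen [Ch] obtained Kato–Usui completions for two particular two-parameter families of Hodge type $(1,2,2,1)$.
* Deng and Robles [DR] proved that a weak fan completing $\Phi$ exists whenever $\dim S=2$. They left the case $\dim S\ge3$ open.
* Deng [De2] treated Calabi–Yau threefold type with degenerations of types I and IV. He keeps only part of $D_\Sigma$, and his target is in general not a logarithmic manifold.
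* Deng and Tsimerman [DT] gave a substitute in all dimensions. They compactify the Stein factorization of $\Phi$, without an ambient space, and their boundary points record nilpotent orbits up to finite data.
* Bakker, Filipazzi, Mauri and Tsimerman [BFMT] constructed the Baily–Borel compactification of a period image. It forgets the extension data of the limits.

### New results

**Theorem A.** *Let $\Gamma$ be neat, and let $\dim S$ and the Hodge numbers be arbitrary. There exist a $\Gamma$-system $\Sigma$ with finitely many orbits, an open subset $\mathcal M\subset\Gamma\backslash D_\Sigma$, and a smooth projective compactification $\bar S$ with simple normal crossing boundary, such that:*

1. *$\mathcal M$ is a Hausdorff logarithmic manifold, locally isomorphic to the charts $X_\sigma$, and $\Gamma\backslash D$ is open and dense in it.*
2. *$\Phi$ extends to a morphism of logarithmic manifolds $\bar\Phi:\bar S\to\mathcal M$.*
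3. *$\bar\Phi(\bar S)$ is a compact algebraic space, and its intersection with $\Gamma\backslash D$ is the closure of $\Phi(S)$.*

So the period image itself is compactified, and its boundary points are $\Gamma$-classes of nilpotent orbits. This extends the completion theorems of [Ch] and [DR] to all dimensions, with one change: $\Sigma$ need not be a weak fan, and we use an open part of $\Gamma\backslash D_\Sigma$. The next theorem shows that weak fans cannot suffice.

Let $\mathcal U_d\subset|\mathcal O_{\mathbb P^3}(d)|$ be the space of smooth surfaces of degree $d$, with the variation given by primitive $H^2$.

**Theorem B.** *Let $d\ge5$. Then $S=\mathcal U_d$ has the following property.*

> *For every connected finite étale cover $S'\to S$, every $\Gamma\subset G_{\mathbb Z}$ containing its monodromy group, and every weak fan $\Sigma$ strongly compatible with $\Gamma$, the image of $S'$ in $\Gamma\backslash D_\Sigma$ lies in no compact set.*

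*In particular, the period map has no continuous extension from any compactification of $S'$ to $\Gamma\backslash D_\Sigma$. For each $n$ with $3\le n<\dim\mathcal U_d$, the same property holds for some family of smooth surfaces of degree $d$ with neat monodromy over a smooth quasi-projective base $S$ of dimension $n$.*

The bound $n\ge3$ is sharp by [DR]. The bound $d\ge5$ is sharp because $D$ is a point or Hermitian symmetric for $d\le4$. The counterexamples to the complete fan conjecture in [Wa, De1] concern one fan that accommodates all nilpotent orbits. Theorem B excludes even a weak fan chosen for a single period map.

We do not address the projectivity of the completed image, which is conjectured in [DT].

## 2. Quoted results

For nilpotent orbits, write $(\rho,Y)\preceq(\sigma,Z)$ if $\rho^\circ\subset\sigma^\circ$ and $Y\subset Z$. Suppose $(\sigma,F)$ generates a nilpotent orbit. Directly from the definition, so does $(\rho,F)$ whenever $\rho^\circ\subset\sigma^\circ$. Also, each face of $\sigma$ generates one with $\exp(iyN)F$, for $N\in\sigma^\circ$ and $y\gg0$.

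**(Q1)** [CK, CKS] If $\sigma$ generates a nilpotent orbit, the weight filtration $W(N)$ is constant on the interior of each face of $\sigma$. If $\rho$ is a nilpotent cone and $W(N)=W$ is constant on $\rho^\circ$, then $(\rho,F)$ generates a nilpotent orbit if and only if $(W,F)$ is a mixed Hodge structure polarized by every $N\in\rho^\circ$.

**(Q2)** [KU, Theorems A and B] The chart $X_\sigma$ is a Hausdorff logarithmic manifold in which $\Gamma_\sigma\backslash D$ is open and dense. For a face $\rho$ of $\sigma$, the map $X_\rho\to X_\sigma$ is a local isomorphism.

Consider a variation on a punctured polydisc with monodromy in $\Gamma_\sigma$, and let $(\sigma_t,Z_t)$ be its nilpotent orbit [Sch] at a point $t$ of the polydisc. Suppose that for each $t$ there is a nilpotent orbit $p_t\succeq(\sigma_t,Z_t)$ whose cone is a face of $\sigma$. Then $t\mapsto p_t$ is a morphism from the polydisc to $X_\sigma$.

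**(Q3)** [KU, §5.3 and Chapter 7; KNU2, Theorem 2.3] There is a Hausdorff space $D^\sharp_{\rm val}\supset D$ on which $\Gamma$ acts properly. Its points are certain triples $(A,\mathcal V,Y)$, where $A\subset\mathfrak g_{\mathbb Q}$ is a subspace, $\mathcal V\subset A^*$ is a submonoid, and $Y\subset\check D$ is an $\exp(iA_{\mathbb R})$-orbit. Say that a cone $\rho$ *carries* the triple if $(\rho\cap A)^\vee\subset\mathcal V$.

For each $\sigma$ there is a space $D^\sharp_{\sigma,\rm val}\supset D$, continuously included in $D^\sharp_{\rm val}$, with a proper map
$$\Gamma_\sigma\backslash D^\sharp_{\sigma,\rm val}\to X_\sigma,\qquad (A,\mathcal V,Y)\mapsto(\rho,\exp(\rho_{\mathbb C})Y).$$
Here $\rho$ is the smallest face of $\sigma$ carrying the triple.

**(Q4)** [DR, Theorem 2.2] Let $\rho,\sigma$ be nilpotent cones of any dimensions, with centralizers $Z(\rho),Z(\sigma)$ in $G_{\mathbb Z}$. The elements $\gamma\in G_{\mathbb Z}$ for which $\gamma\rho$ and $\sigma$ are linked lie in finitely many double cosets $Z(\sigma)\gamma Z(\rho)$. Consequently they induce only finitely many maps $\gamma:\rho_{\mathbb R}\cap\gamma^{-1}\sigma_{\mathbb R}\to\sigma_{\mathbb R}$.

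## 3. Limits in the charts

Let $\Sigma$ be any $\Gamma$-system.

**Lemma 1.** *If $x\in X_\tau$ and $x'\in X_{\tau'}$ have the same image in $\Gamma\backslash D_\Sigma$, there is an isomorphism of neighborhoods that takes $x$ to $x'$ and commutes with $q_\tau,q_{\tau'}$. In particular, each $q_\tau$ is open.*

*Proof.* Represent $x$ by $(\rho,Z)$ and $x'$ by $\gamma(\rho,Z)$. Use the local isomorphisms $X_\tau\leftarrow X_\rho\xrightarrow{\gamma}X_{\gamma\rho}\to X_{\tau'}$. ∎

**Lemma 2.** *Let $x_\alpha\in D$ and $\gamma_\alpha\in\Gamma$ be nets such that $x_\alpha\to(\tau,Z)$ in $X_\tau$ and $\gamma_\alpha x_\alpha\to(\tau',Z')$ in $X_{\tau'}$. Then there is $\gamma\in\Gamma$ such that $\gamma_\alpha\in\Gamma_{\tau'}\gamma\Gamma_\tau$ along a subnet, and*
$$\gamma\tau^\circ\cap\tau'^\circ\ne\emptyset,\qquad \gamma Z\cap Z'\neq\emptyset.$$

*Proof.* Use the proper maps in (Q3). After passing to a subnet and translating by elements of $\Gamma_\tau$ and $\Gamma_{\tau'}$, the two nets converge in $D^\sharp_{\rm val}$ to points $\zeta$ and $\zeta'$ over $(\tau,Z)$ and $(\tau',Z')$. Since $\Gamma$ acts properly, $\gamma_\alpha$ has a constant value $\gamma$ along a further subnet. Since the space is Hausdorff, $\gamma\zeta=\zeta'$.

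Write $\zeta'=(A,\mathcal V,Y)$. Then $Y\subset\gamma Z\cap Z'$. Both $\gamma\tau$ and $\tau'$ carry $\zeta'$, and none of their proper faces does. The dual of an intersection of cones is the sum of their duals, so $\gamma\tau\cap\tau'$ also carries $\zeta'$. It therefore lies in no proper face of either cone, and its interior lies in both interiors. ∎

Let $\nu$ be a ray generated by the logarithm of a unipotent element of $\Gamma$. Say that $\Omega\subset D$ *approaches* a nilpotent orbit $(\nu,Y)$ if this point lies in the closure of the image of $\Omega$ in $X_\nu$. This condition is unchanged if $\Gamma$ is replaced by a subgroup of finite index. By (Q2), the lifted period image of a punctured disc with monodromy ray $\nu$ approaches its nilpotent orbit.

**Lemma 3.** *Let $K\subset\Gamma\backslash D_\Sigma$ be compact.*

*(a) The cones of the points of $K$ form finitely many $\Gamma$-orbits.*

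*(b) Suppose $K$ contains the image of $\Omega$, and $\Omega$ approaches $(\nu,Y)$. Then $(\nu,Y)\preceq(\tau,Z)$ for some $(\tau,Z)$ whose class is in $K$.*

*Proof.* (a) Finitely many of the open sets $q_\tau(X_\tau)$ cover $K$.

(b) Take a net in $\Omega$ converging to $(\nu,Y)$ in $X_\nu$. A subnet converges in $K$ to the class of some $(\tau,Z)$. Since $q_\tau$ is open, $\Gamma$-translates of a further subnet converge to $(\tau,Z)$ in $X_\tau$. By Lemma 2, after translating $(\tau,Z)$, the sets $\nu^\circ\cap\tau^\circ$ and $Y\cap Z$ are nonempty. Since $\nu$ is a ray, this gives $\nu^\circ\subset\tau^\circ$ and $Y\subset Z$. ∎

We also need the following standard fact (compare [KU, §7.4]).

**Lemma 4.** *If $\Gamma$ is neat, the stabilizer in $\Gamma$ of a nilpotent orbit $(\tau,Z)$ is $\Gamma_\tau$.*

*Proof.* Let $\gamma$ stabilize $(\tau,Z)$. It permutes the primitive generators of $\tau$, so by neatness it fixes $\tau$ pointwise. For $F\in Z$, write $\gamma F=e^XF$ with $X\in\tau_{\mathbb C}$. Then $\gamma$ preserves the polarized integral Hodge structures on the primitive parts of $\mathrm{gr}^W$. It therefore has finite order on $\mathrm{gr}^W$, and by neatness it is trivial there.

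Thus $\log\gamma\in W_{-1}\mathfrak g_{\mathbb R}$ and $\log\gamma-X\in F^0\mathfrak g$. The class of $\log\gamma$ in $\mathrm{gr}^W_{-1}\mathfrak g$ is real and lies in $F^0$, so it vanishes. Hence $\log\gamma$ lies in $W_{-2}\cap F^{-1}\cap\bar F^{-1}$, which is contained in the Deligne summand $I^{-1,-1}$. So $\log\gamma-X\in I^{-1,-1}\cap F^0=0$. ∎

## 4. Subdividing the monodromy cones

Assume $\Gamma$ is neat. Fix a smooth projective compactification $\hat S$ with simple normal crossing boundary $\bigcup D_i$. Let $s\in\hat S$ lie on exactly the components $D_i$, $i\in I$. A local branch of the period map at $s$ gives monodromy logarithms $N_i$ and a nilpotent orbit $(\sigma_s,Z_s)$. Here $\sigma_s$ is the image of
$$\mathbb R^I_{\ge0}\to\mathfrak g_{\mathbb R},\qquad a\mapsto\sum a_iN_i.\tag{1}$$
Along a connected stratum this map is constant up to $\Gamma$. So the set $\mathcal C$ of all $\Gamma$-translates of faces of the $\sigma_s$ has finitely many orbits.

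The next proposition is related to the combinatorial monodromy complexes of [DT]. It asks for compatibility only when the *original* cones are linked. A weak fan would also require it when the smaller cones of the subdivision are linked.

**Proposition 5.** *There are finite fans $\Sigma(\sigma)$ with support $\sigma$, for $\sigma\in\mathcal C$, such that:*

*(a) $\Sigma(\gamma\sigma)=\gamma\Sigma(\sigma)$ for all $\gamma\in\Gamma$.*

*(b) If $\sigma$ and $\sigma'$ are linked, or one is a face of the other, then $\sigma\cap\sigma'$ is the support of a common subfan of $\Sigma(\sigma)$ and $\Sigma(\sigma')$.*

*Proof.* Let $\sigma_1,\dots,\sigma_m$ represent the orbits. A *move* is a partial map
$$\gamma:\sigma_i\cap\gamma^{-1}\sigma_j\to\sigma_j\qquad(\gamma\in\Gamma)$$
for which $\gamma\sigma_i$ and $\sigma_j$ are linked, or one is a face of the other. By (Q4) there are finitely many moves. They include the identities and are closed under inverses. Let $\mathcal G$ be the set of their composites, regarded as partial maps of $\bigsqcup\sigma_i$. The domain of each composite is a cone.

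**Step 1: $\mathcal G$ is finite.** We show, by induction on $\dim\rho$, that the elements of $\mathcal G$ have finitely many restrictions to any given cone $\rho\subset\sigma_i$. The case $\rho=0$ is clear. Call $\phi\in\mathcal G$ *full* if $P=\rho\cap\operatorname{dom}\phi$ has the same dimension as $\rho$.

Let $\phi$ be full, induced by $\gamma$, with target $\sigma_j$. Let $\sigma'$ be the face of $\sigma_j$ with $\gamma P^\circ\subset\sigma'^\circ$. Then $\gamma\rho\subset\sigma'_{\mathbb R}$. Choose $F$ such that $(\sigma',F)$ generates a nilpotent orbit.

Since $\rho^\circ$ lies in the interior of a face of $\sigma_i$, the weight filtration is constant on $\gamma\rho^\circ$. It equals $W=W(\sigma')$. Each $N\in\gamma\rho^\circ$ is therefore a $(-1,-1)$-morphism of $(W,F)$ with nondegenerate Hodge–Riemann forms. These forms are positive for $N\in\gamma P^\circ$, hence on all of $\gamma\rho^\circ$ by connectedness. By (Q1), $\gamma\rho$ and $\sigma'$ are linked.

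By (Q4), full composites thus induce only finitely many linear maps on $\rho_{\mathbb R}$. The initial segments of a full composite are full. Hence its domain in $\rho$ is an intersection of preimages of domains of moves under these finitely many linear maps. So there are finitely many full restrictions.

A composite that is not full has the form $\psi\circ\mu\circ\phi$, where $\phi$ is full, $\mu$ is a move, and $\mu\circ\phi$ is not full. There are finitely many maps $\mu\circ\phi|_\rho$, and the image of each is a cone of smaller dimension. Applying the induction hypothesis to these images proves Step 1.

**Step 2: an invariant subdivision.** Let $\mathcal A$ be a finite fan whose support $Y\subset\bigsqcup\sigma_i$ is $\mathcal G$-stable. We claim that $\mathcal A$ has a refinement with the following property: for every $\phi\in\mathcal G$, the set $Y\cap\operatorname{dom}\phi$ is a union of cones, and $\phi$ maps these to cones.

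We argue by induction on $n=\dim Y$, the case $n=0$ being clear. First refine $\mathcal A$ so that each $Y\cap\operatorname{dom}\phi$ is a union of cones. Call the interiors of the $n$-dimensional cones *chambers*. They are open in $Y$. Let $Y'$ be the $\mathcal G$-saturation of the union of the other cones. By Step 1 it is a finite union of cones of dimension less than $n$.

For $x\in Y\setminus Y'$, let $a(x)$ be the chamber containing $x$, and put
$$c(x)=\{y\in a(x):\ \phi(y)\in a(\phi x)\text{ for all }\phi\in\mathcal G\text{ defined at }x\}.$$
The same elements of $\mathcal G$ are defined at all points of $a(x)$. Hence $c(x)$ is the interior of an $n$-dimensional cone. Moreover, $y\in c(x)$ implies $y\notin Y'$ and $c(y)=c(x)$. So finitely many sets $c(x)$ partition $Y\setminus Y'$, and their boundaries lie in $Y'$. Since $\mathcal G$ is closed under composites and inverses, $\phi(c(x))=c(\phi x)$ whenever $\phi$ is defined at $x$.

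Choose a fan on $Y'$ that subdivides the lower-dimensional cones of $\mathcal A$ and the proper faces of the cones $\overline{c(x)}$. Apply the induction hypothesis to it. Then subdivide each $\overline{c(x)}$ by joining its subdivided boundary to the sum of its primitive generators in $\mathfrak g\cap\operatorname{End}V$. This construction commutes with $\mathcal G$, which proves the claim.

Apply the claim to $Y=\bigsqcup\sigma_i$, and transport the resulting fans by $\Gamma$. Invariance under moves shows that this is well defined and gives (a) and (b). ∎

## 5. Proof of Theorem A

Put $\Sigma=\bigcup_{\sigma\in\mathcal C}\Sigma(\sigma)$. It is a $\Gamma$-system with finitely many orbits.

**The compactification.** For each connected stratum of $\hat S$, choose finitely many rational hyperplanes cutting out the cones of $\Sigma(\sigma_s)$. Pull their equations back by (1) to integral forms $\sum c_ia_i$. To each form attach the ideal
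$$\mathcal O\Big(-\sum_{c_i>0}c_iD_i\Big)+\mathcal O\Big(\sum_{c_i<0}c_iD_i\Big).$$
Let $\bar S\to\hat S$ be a projective log resolution of these finitely many ideals that is an isomorphism over $S$.

Let $s'\in\bar S$ lie over $s\in\hat S$, and use compatible branches. The local equations of the $D_i$ pull back to units times monomials. Hence $(\sigma_{s'},Z_{s'})\preceq(\sigma_s,Z_s)$. Each ideal above is principal at $s'$, so one of its two monomial generators divides the other. Thus $\sigma_{s'}$ lies on one side of each chosen hyperplane, and so in a cone of $\Sigma(\sigma_s)$.

Let $\tau_{s'}$ be the smallest such cone, and put $p_{s'}=(\tau_{s'},\exp(\tau_{s',\mathbb C})Z_{s'})$. This is a nilpotent orbit, and
$$(\sigma_{s'},Z_{s'})\preceq p_{s'}\preceq(\sigma_s,Z_s).\tag{2}$$
Define $\bar\Phi(s')$ to be the class of $p_{s'}$.

Let $t'$ be near $s'$, with image $t\in\hat S$. The interior of $\sigma_t$ lies in the interior of a face of $\sigma_s$, so $\sigma_t$ is linked to that face. Proposition 5 gives $\Sigma(\sigma_t)\subset\Sigma(\sigma_s)$. Since $\sigma_{t'}\subset\tau_{s'}$, the cone $\tau_{t'}$ is a face of $\tau_{s'}$. By (Q2), $\bar\Phi$ lifts near $s'$ to a morphism into $X_{\tau_{s'}}$. In particular $\bar\Phi$ is continuous, and $K=\bar\Phi(\bar S)$ is compact.

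**Separation along $K$.** We have the following property.

> $(*)$ If $(\tau,Z)$ and $(\tau',Z')$ represent points of $K$, and both $\tau^\circ\cap\tau'^\circ$ and $Z\cap Z'$ are nonempty, then $(\tau,Z)=(\tau',Z')$.

Indeed, (2) gives $\tau\in\Sigma(\sigma)$ and $\tau'\in\Sigma(\sigma')$ for linked cones $\sigma,\sigma'\in\mathcal C$. Proposition 5(b) gives $\tau=\tau'$, and then $Z=Z'$.

Let $p=(\tau,Z)$ represent a point of $K$. We claim that $q_\tau$ is injective near $p$. If not, every neighborhood of $p$ contains two distinct points with the same image. By Lemma 1 and (Q2), they can be taken in $\Gamma_\tau\backslash D$. This gives nets $x_\alpha$ and $\gamma_\alpha x_\alpha$ converging to $p$, with $\gamma_\alpha\notin\Gamma_\tau$. The element $\gamma$ of Lemma 2 fixes $p$ by $(*)$, so it lies in $\Gamma_\tau$ by Lemma 4. Then $\gamma_\alpha\in\Gamma_\tau$ along a subnet, a contradiction.

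Let $\mathcal M_1$ be the union of $\Gamma\backslash D$ and the images of these neighborhoods of injectivity. It is open. By Lemma 1 the transition maps are isomorphisms of logarithmic manifolds. They satisfy the cocycle condition because they do so on the dense subset $\Gamma\backslash D$. So $\mathcal M_1$ is a logarithmic manifold, possibly not Hausdorff.

Let $R\subset\mathcal M_1\times\mathcal M_1$ be the closure of the diagonal minus the diagonal. It is closed, because $\mathcal M_1$ is locally Hausdorff. The two points of a pair in $R$ are limits of one net in $\Gamma\backslash D$, so Lemma 2 applies to them. With $(*)$, it shows that $R$ misses $K\times K$. It also shows that no pair in $R$ has a member in $\Gamma\backslash D$, since only the zero cone has $0$ in its interior.

By compactness, $K$ has an open neighborhood $O\subset\mathcal M_1$ with $(O\times O)\cap R=\emptyset$. Then $\mathcal M=O\cup\Gamma\backslash D$ is Hausdorff. This proves assertions 1 and 2.

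**The image** (compare Usui [Us]). Near a point $p\in K$, the manifold $\mathcal M$ is a subset of an analytic space $\mathcal Z$, with a possibly finer topology and the restricted structure sheaf. Take a compact neighborhood $B$ of $p$ in $K$ inside this chart. Then $\bar\Phi^{-1}(\operatorname{int}B)\to\mathcal Z\setminus\partial B$ is proper and holomorphic. Its image $\operatorname{int}B$ is analytic by Remmert's theorem.

So $K$ is a compact analytic space and the image of a projective variety. It is therefore Moishezon, hence an algebraic space. Finally, $K$ is the closure of $\Phi(S)$ in $\mathcal M$. This proves assertion 3. ∎

## 6. An obstruction in lattice theory

Let $U$ be the even unimodular hyperbolic plane, and take $E_7$ negative definite. Let $\Lambda$ be a nondegenerate even lattice. Call a sublattice $K\subset\Lambda$, or a basis of it, *coprimitive* if the pairing gives a surjection $\Lambda\to K^\vee$. A primitive sublattice of a coprimitive sublattice is coprimitive.

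Throughout this section we assume:

> **(L)** $\Lambda$ contains a coprimitive sublattice $M=U\oplus E_7$, and $M^\perp$ contains a copy of $U\oplus U$.

Let $e,f$ be the standard isotropic basis of $U\subset M$. Let $C$ be the half of $\{x\in M_{\mathbb R}:x^2\ge0\}$ containing $e$ and $f$. Non-proportional vectors of $C$ have positive product. Let $\mathsf E\subset O(\Lambda)$ be the group generated by Eichler transvections.

We use Eichler's criterion [GHS, Proposition 3.3]. In an even lattice containing $U\oplus U$, two primitive vectors of the dual lattice are related by a product of transvections if they have the same square and their difference lies in the lattice.

**Lemma 6.** *(a) A coprimitive vector of square $2n$ is $\mathsf E$-equivalent to $e+nf$.*

*(b) Two coprimitive pairs $(u,w)$ and $(u',w')$ with the same Gram matrix and $u^2>0$ are $\mathsf E$-equivalent.*

*Proof.* Part (a) is Eichler's criterion. For (b), we may assume $u=u'=e+nf$. The projections of $w$ and $w'$ are primitive vectors of $(u^\perp)^\vee$. They have equal squares, and their difference is $w-w'\in u^\perp$. Apply the criterion in $u^\perp\supset M^\perp$. The transvections of $u^\perp$ extend to transvections of $\Lambda$ fixing $u$. ∎

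Choose $\xi\in E_7^\vee$ with $\xi^2=-3/2$. Choose roots $\alpha_1,\alpha_2,\alpha_3\in E_7$ with $\alpha_1\cdot\alpha_2=1$ and $\alpha_1\cdot\alpha_3=0$. Put
$$y_0=0,\qquad y_1=\alpha_1,\qquad y_2=\alpha_1+\alpha_3,\qquad y_3=\alpha_1-\alpha_2.$$
Then $y_j^2=-2j$, and
$$2\xi+y_j\in E_7\setminus2E_7.\tag{3}$$
Indeed, otherwise $y_j/2\in\xi+E_7$. Comparing squares modulo $2$ forces $j=3$. But $y_3\cdot\alpha_1$ is odd, so $y_3/2\notin E_7^\vee$.

Define five cones in $C$:
$$\kappa_j=C\cap\big(\mathbb Rf+\mathbb R(2e+2\xi+y_j)\big)\quad(0\le j\le3),\qquad \kappa_4=\langle f,\ e+f,\ e+2f+\alpha_1\rangle.$$
The first four are rational, because a rational plane of signature $(1,1)$ with one rational isotropic line has two. All five have dimension at most three, and their interiors lie in $C^\circ$.

**Proposition 7.** *There is no set $\mathcal T$ of cones in $\Lambda_{\mathbb R}$, closed under faces, with the following four properties.*

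* **(T1)** *The products $v\cdot w$, for primitive generators $v,w$ of a common cone of $\mathcal T$ (possibly $v=w$), are bounded.*
* **(T2)** *Each cone of $\mathcal T$ lies in $gC$ for some $g\in\mathsf E$.*
* **(T3)** *For all $g\in\mathsf E$, all $j$, and all rational $\lambda\in\kappa_j^\circ$, there is $\tau\in\mathcal T$ with $g\lambda\in\tau\subset gC$.*
* **(T4)** *If $\tau,\tau'\in\mathcal T$ lie in a common subspace of signature $(1,k)$, and $\tau^\circ\cap\tau'^\circ$ contains a vector of positive square, then $\tau=\tau'$.*

*Proof.* Suppose $\mathcal T$ exists. We may replace it by $g\mathcal T$ for any $g\in\mathsf E$.

**Step 1.** *Let $\rho\in\mathcal T$ be two-dimensional, and let $v,w\in\rho$ be a basis of $\rho_{\mathbb R}\cap\Lambda$. Then $(v-w)^2\ge0$.*

Suppose not, and write $(v-w)^2=-2-2j-8r$ with $r\ge0$ and $0\le j\le3$. We find a translate of $\kappa_j$ that crosses $\rho$.

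Choose a hyperbolic plane $\langle e',f'\rangle\subset M^\perp$. Since $M$ is coprimitive, $\Lambda$ contains a vector $\xi+t_0$ with $t_0\perp M$. We may assume $t_0\perp e',f'$. Since $\Lambda$ is even, $t_0^2\in-\frac12+2\mathbb Z$. So there is an integer $k$ for which $t=t_0+e'+kf'$ has $t^2=-\frac12-2r$. Both $\xi+t$ and $\xi-t$ lie in $\Lambda$. Put
$$v_1=e+af+\xi+t,\qquad w_1=e+bf+\xi+y_j-t,$$
with integers $a,b$ chosen so that $v_1^2=v^2$ and $w_1^2=w^2$. We have
$$(v_1-w_1)^2=y_j^2+4t^2=(v-w)^2.$$
Hence $(v_1,w_1)$ and $(v,w)$ have the same Gram matrix. The sum
$$u=v_1+w_1=2e+(a+b)f+2\xi+y_j$$
satisfies $u^2=(v+w)^2>0$ and $u\cdot f=2$. So $u\in\kappa_j^\circ$.

The pair $(v,w)$ is coprimitive by (T2). So is $(v_1,w_1)$. To see this, note that its products with $f$ and $f'$ are $(1,1)$ and $(1,-1)$. By (3) and (L), some vector of $\Lambda$ has odd product with $u$. These three pairs of products generate $\mathbb Z^2$.

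Lemma 6(b), applied to $(u,w_1)$ and $(v+w,w)$, gives $g\in\mathsf E$ with $gv_1=v$ and $gw_1=w$. By (T3), after passing to a face, $gu$ is interior to some $\tau\in\mathcal T$ with $\tau\subset gC$. It is also interior to $\rho$. Both cones lie in $g(M_{\mathbb R}\oplus\mathbb Rt)$, which has signature $(1,9)$. By (T4), $\rho=\tau$. This is impossible, since $v=gv_1\notin gM_{\mathbb R}$.

**Step 2.** *Let $\rho\in\mathcal T$ be a two-dimensional cone in $C$ whose primitive generators $v,w$ satisfy $w^2\le v^2$. Then $v$ is the sum of two vectors of $C\cap M\cap\rho_{\mathbb R}$, neither proportional to $v$.*

Complete $v$ to a basis of $\rho_{\mathbb R}\cap\Lambda$ by a vector $w'=(w+qv)/p$, with integers $0\le q<p$. By Step 1, $c=w'-v$ lies in $C\cup(-C)$. If $c\in C$, then $w=(p-q)v+pc$ gives $w^2\ge v^2+2v\cdot c>v^2$, which is excluded. So $-c\in C$, and $v=w'+(-c)$.

**Step 3.** By (T1), some ray of $\mathcal T$ has a primitive generator $v$ of maximal square. Write $v^2=2n\ge0$.

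Suppose $n=0$. By (T3), some cone of $\mathcal T$ in $C$ contains a vector of positive square. It is not a ray, so it has a two-dimensional face. Step 2 writes an isotropic vector as the sum of two non-proportional vectors of $C$, which is impossible.

So $n\ge1$. By (T2) and Lemma 6(a), we may assume $v=e+nf$, which lies in $\kappa_4$. Fix a rational $\lambda\in\kappa_4^\circ$ and put $\lambda_k=v+\lambda/k\in\kappa_4^\circ$. By (T3), choose $\tau_k\in\mathcal T$ with $\lambda_k\in\tau_k\subset C$.

Only finitely many cones $\tau_k$ occur. To see this, write $\lambda_k=\sum a_iv_i$, where $a_i\geq0$ and the $v_i$ are the primitive generators of $\tau_k$. Since $v\cdot v_i\ge1$, the sum $\sum a_i\le v\cdot\lambda_k$ is bounded. By (T1), the numbers $v\cdot v_i\le\lambda_k\cdot v_i$ are bounded. So all the $v_i$ lie in a fixed compact subset of $C$.

Thus one cone $\tau$ occurs infinitely often. It contains $v$ and is not contained in $U_{\mathbb R}$. By (T4), the face of $\tau$ with $v$ in its interior is the ray $\mathbb R_{\ge0}v$. The two-dimensional faces of $\tau$ containing this ray span $\tau_{\mathbb R}$, so one of them is not contained in $U_{\mathbb R}$.

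Apply Step 2 to that face. It writes $v$ as the sum of two vectors of $C\cap M$ outside $U_{\mathbb R}$. Each has product at least $1$ with $f$. This contradicts $v\cdot f=1$. ∎

## 7. Surfaces in $\mathbb P^3$

Let $d\ge5$, and let $V$ be the primitive cohomology lattice of a smooth surface of degree $d$. It is even. A point of $D$ is an isotropic subspace $F^2\subset V_{\mathbb C}$ of dimension $p=\binom{d-1}3$ on which $x\cdot\bar x$ is positive definite. Let $\Omega_d\subset D$ be the image of the universal cover of $\mathcal U_d$.

By Ebeling and Beauville [Eb, Be], the monodromy group contains every isometry of $V$ that acts trivially on $V^\vee/V$ and lies in the identity component of $O(V_{\mathbb R})$. In particular, it has finite index in $O(V)$ and contains all Eichler transvections.

Given an orthogonal splitting $V=\langle\delta,\delta'\rangle\oplus\Lambda$, where $\delta,\delta'$ is a standard basis of a hyperbolic plane, put
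$$N_\mu x=(x\cdot\delta)\mu-(x\cdot\mu)\delta\qquad(\mu\in\Lambda_{\mathbb C}).$$
These operators commute. The vector $\omega=\exp(N_\mu)\delta'=\delta'+\mu-\frac12\mu^2\delta$ satisfies
$$\omega^2=0,\qquad\omega\cdot\bar\omega=2(\operatorname{Im}\mu)^2.\tag{4}$$

**Proposition 8.** *There are such a splitting, a sublattice $M\subset\Lambda$ satisfying (L), and a subspace $H_0\subset\Lambda_{\mathbb C}$ such that:*

*(a) The vectors of $\Lambda_{\mathbb Q}$ orthogonal to $H_0$ are exactly those of $M_{\mathbb Q}$.*

*(b) For every $\mu\in M_{\mathbb C}$ with $\operatorname{Im}\mu\in C^\circ$, the point $\mathbb C\exp(N_\mu)\delta'\oplus H_0$ lies in the closure $\overline{\Omega}_d$ of $\Omega_d$ in $D$.*

The idea is that smoothing an exceptional unimodal singularity splits off a Hodge structure of K3 type. This goes back to Pinkham; see [GPSZ] for its use with surfaces of general type.

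*Proof.* **Step 1: a family of singular surfaces.** The polynomial
$$\varphi=z^2+x^3y+y^5$$
has degree $30$ for the weights $(8,6,15)$ of $(x,y,z)$. It defines the singularity $Z_{11}$. Its Milnor lattice is $L\cong U\oplus U\oplus E_7$ [Br2], and its geometric genus is one [La]. Since $L$ is nondegenerate, the link is a rational homology sphere.

Let $P_k$ be the space of polynomials of degree at most $k$, and put $J=x^4P_{d-4}+z^3P_{d-3}$. Put $a_0=\varphi$ if $d=5$, and $a_0=\varphi+y^d$ if $d>5$. For $a$ in the affine space $A=a_0+J$, let $\mathcal X_a\subset\mathbb P^3$ be the surface it defines.

All terms of $a-\varphi$ have weight greater than $30$. So $\mathcal X_a$ has a $Z_{11}$ point at the origin, and the family is topologically trivial near that point. On the line $\ell=\{x=z=0\}$, the polynomial $a$ has degree $d$ and only simple zeros apart from the origin. So $\mathcal X_a$ has no other singular point on $\ell$.

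The linear system $J$ embeds $\mathbb P^3\setminus\ell$. Let $\Delta\subset A$ be the proper closed subset where $\mathcal X_a$ has a further singularity. By the theory of Lefschetz pencils [Vo, Chapters 2–3], this singularity is a single node outside codimension two in $A$.

Let $\mathbb H$ be the local system on $A\setminus\Delta$ of degree-zero classes in $H_2(\mathcal X_a\setminus0,\mathbb Q)$. Its monodromy is generated by reflections in the vanishing cycles of these nodes. Its fiber is the orthogonal complement of the hyperplane class $h$ and the exceptional curves in $H^2$ of a resolution of $\mathcal X_a$.

For $P\in P_{d-4}$, put $\omega_P=\operatorname{Res}(P\,dx\,dy\,dz/a)$. Since the singularity has geometric genus one, the forms with $P(0)=0$ are holomorphic on the resolution. They span a positive isotropic subspace $H_a\subset\mathbb H_a\otimes\mathbb C$ of dimension $p-1$.

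**Step 2: for very general $a$, no nonzero class in $\mathbb H_a$ is orthogonal to $H_a$.** First, $\mathbb H$ has no invariants. The total space $\mathcal X^*=\bigcup_{a\in A}(\mathcal X_a\setminus0)$ is smooth. Outside a subset of codimension two, it is an affine-space bundle over $\mathbb P^3\setminus\ell$. Hence $H^2(\mathcal X^*,\mathbb Q)=\mathbb Qh$. Apply the global invariant cycle theorem to a smooth compactification of $\mathcal X^*$. It shows that an invariant class restricts on a general $\mathcal X_a\setminus0$ to a multiple of $h$. Having degree zero, the class vanishes.

By Baire's theorem, for very general $a$, the classes orthogonal to $H_a$ remain so under all parallel transport. They form a local subsystem $\mathbb K\subset\mathbb H$. If $\mathbb K\ne0$, some reflection moves an element of $\mathbb K$, so $\mathbb K$ contains the vanishing cycle of a node $q\neq0$.

Since $d\ge5$, there is a section $P$ of $\mathcal O(d-4)$ vanishing at the origin but not at $q$. Write a smoothing of the node as $u_1^2+u_2^2+u_3^2=\epsilon$. The period of $\omega_P$ on the vanishing cycle is $c\epsilon+o(\epsilon)$ with $c\ne0$. This contradiction shows $\mathbb K=0$.

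Fix a very general $a$, and put $H_0=H_a$.

**Step 3: limits of periods.** The monomials
$$1,\ y,\ y^2,\ y^3,\ y^4,\ x,\ xy,\ xy^2,\ xy^3,\ x^2,$$
together with $xy^4$, form a basis of the Jacobian ring of $\varphi$. Call these ten $m_i$, and let $w_i<30$ be their weights. For $s\in\mathbb C^{10}$ near $s^0=(-1,0,\dots,0)$ and small $\epsilon>0$, put
$$\varphi_s=\varphi+\sum s_im_i,\qquad a_{s,\epsilon}=a+\sum\epsilon^{30-w_i}s_im_i.$$
Then, as $\epsilon\to0$,
$$\epsilon^{-30}a_{s,\epsilon}(\epsilon^8x,\epsilon^6y,\epsilon^{15}z)\longrightarrow\varphi_s.\tag{5}$$

The polynomial $a_{s,\epsilon}$ defines a smoothing $\mathcal X_{s,\epsilon}$ of $\mathcal X_a$. The rescaled cycles of the affine surface $\{\varphi_s=0\}$ span its Milnor lattice $L\subset V$. Since the link is a rational homology sphere, $V_{\mathbb Q}=L_{\mathbb Q}\oplus\mathbb H_a$. The second summand is represented by cycles away from the origin.

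Let $\eta_s\in L_{\mathbb C}$ be the class of $\operatorname{Res}(dx\,dy\,dz/\varphi_s)$, and consider the forms $\omega_P$ on $\mathcal X_{s,\epsilon}$. Their periods on $\mathbb H_a$ converge to those on $\mathcal X_a$. On $L$, we use (5) and the fact that $dx\,dy\,dz$ has weight $29$. The periods of $\epsilon\omega_1$ there converge to those of $\eta_s$, and those of $\omega_P$ are $O(\epsilon^5)$ if $P(0)=0$. Provided $\eta_s\ne0$, it follows that
$$H^{2,0}(\mathcal X_{s,\epsilon})\longrightarrow\mathbb C\eta_s\oplus H_0.\tag{6}$$

The classes $\theta_i$ of $\operatorname{Res}(m_i\,dx\,dy\,dz/(\varphi-1))$ are linearly independent [Br1]. In particular $\eta_s\ne0$ near $s^0$. The periods of $\operatorname{Res}(m_i\,dx\,dy\,dz/(\varphi-t))$ are homogeneous of degree $(w_i-1)/30$ in $t$. Therefore
$$\frac{\partial\eta_s}{\partial s_i}\Big|_{s^0}=\frac{1-w_i}{30}\,\theta_i.$$
No $w_i$ equals $1$, so $s\mapsto\eta_s$ is an immersion near $s^0$. By (6), $\eta_s^2=0$. The quadric cone in $L_{\mathbb C}$ has dimension ten, so the $\eta_s$ fill an open subset of it. Also by (6), $\eta_s\cdot\bar\eta_s\ge0$, and so strict inequality holds on a nonempty open set.

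Let $D_L=\{[\eta]\in\mathbb PL_{\mathbb C}:\eta^2=0,\ \eta\cdot\bar\eta>0\}$. We have shown that $\mathbb C\eta\oplus H_0\in\overline\Omega_d$ for $[\eta]$ in a nonempty open subset of $D_L$. The set $\overline\Omega_d$ is analytic, by Griffiths' proper extension of the period map [Gr] and Remmert's theorem. So the same holds on a whole connected component of $D_L$.

**Step 4: the lattices.** Write $L=\langle\delta,\delta'\rangle\oplus M$ and $V=\langle\delta,\delta'\rangle\oplus\Lambda$. Replacing $(e,f)$ by $(-e,-f)$ if necessary, the component just found is $\{[\exp(N_\mu)\delta']:\operatorname{Im}\mu\in C^\circ\}$. This proves (b), and Step 2 proves (a). It remains to check (L).

Take $a'=a_0+x^d+b$, with $b$ general in $J\cap P_{d-1}$. The curve at infinity of $\mathcal X_{a'}$ is $x^d+y^d=0$, a union of lines. The term $z^{d-1}$ of $b$ makes the surface smooth at their common point. By Bertini's theorem on the affine part, $a'\notin\Delta$. Transporting one of these lines to $\mathcal X_a\setminus0$ gives an integral class of degree one on $\mathcal X_{s,\epsilon}$ that is orthogonal to $L$.

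The lattice $L$ has discriminant $\pm2$, so it is primitive in the unimodular lattice $H^2(\mathcal X_{s,\epsilon},\mathbb Z)$. Hence every element of $L^\vee$ is induced by an integral class. Subtracting a multiple of the class of degree one, we may take this class in $V$. So $V\to L^\vee$ is onto, and $M$ is coprimitive in $\Lambda$.

Finally, $M^\perp\subset\Lambda$ is the orthogonal complement of $L\oplus\mathbb Zh$ in $H^2$. It is even, its discriminant group has at most two generators, and both of its indices of inertia are at least six. An indefinite even lattice splits off $U$ if its rank exceeds the number of generators of its discriminant group by at least three [Ni, Corollary 1.13.5]. Applying this twice gives $U\oplus U\subset M^\perp$. ∎

## 8. Proof of Theorem B

Identify $\mu\in\Lambda_{\mathbb R}$ with $N_\mu$, and extend $\mathsf E$ by the identity on $\langle\delta,\delta'\rangle$. If $\mu^2\ne0$, the weight filtration of $N_\mu$ is
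$$W_0=W_1=\mathbb Q\delta,\qquad W_2=W_3=\delta^\perp,\qquad W_4=V_{\mathbb Q}.$$
Thus $\mathrm{gr}_2^W=\Lambda_{\mathbb Q}$ and $W_{-2}\mathfrak g_{\mathbb R}=\{N_\mu:\mu\in\Lambda_{\mathbb R}\}$.

Call $\Omega\subset D$ *rich* if the following holds for all $g\in\mathsf E$, all $j$, and all rational $\lambda\in\kappa_j^\circ$: the set $\Omega$ approaches a nilpotent orbit $(\mathbb R_{\ge0}\,g\lambda,Y)$ whose Hodge structure on $\mathrm{gr}^W_2$ has $H^{2,0}=gH_0$.

**Step 1: $\Omega_d$ is rich.** Define $F_0\in\check D$ by $F_0^2=\mathbb C\delta'\oplus H_0$. The set $\Omega_d$ is $\mathsf E$-stable. By Proposition 8(b), the points $\exp(iyN_{g\lambda})gF_0$ lie in $\overline\Omega_d$ for $y>0$. As $y\to\infty$, they converge in the chart to the nilpotent orbit generated by $(\mathbb R_{\ge0}\,g\lambda,gF_0)$.

**Step 2: rich sets admit no completion by a weak fan.** Let $\Gamma$ have finite index in $O(V)$, and let $\Sigma$ be a weak fan strongly compatible with $\Gamma$. Suppose the image of a rich set lies in a compact subset of $\Gamma\backslash D_\Sigma$.

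For each $g$ and $\lambda$, Lemma 3(b) gives $(\tau,Z)\succeq(\mathbb R_{\ge0}\,g\lambda,Y)$ with class in that compact set. Let $\mathcal T\subset\Sigma$ consist of these cones $\tau$ and their faces. We verify the properties in Proposition 7.

Such a cone $\tau$ has weight filtration $W$, so it lies in $W_{-2}\mathfrak g_{\mathbb R}=\Lambda_{\mathbb R}$. For a rational $\mu\in\tau$, the operator $N_\mu$ is a $(-1,-1)$-morphism sending the generator $\delta'$ of $\mathrm{gr}_4^W$ to $\mu\in\mathrm{gr}^W_2$. Hence $\mu\perp gH_0$, and $\mu\in gM_{\mathbb Q}$ by Proposition 8(a). Constancy of $W$ gives $\mu^2\ne0$ on $\tau^\circ$. Since $g\lambda\in\tau^\circ$, we get $\tau\subset gC$. This proves (T2) and (T3).

By Lemma 3(a), these cones lie in finitely many $\Gamma$-orbits. An element carrying one of them to another preserves $W$, so it sends $\delta$ to $\pm\delta$. It therefore acts on the $N_\mu$ through an isometry of $\Lambda$. This proves (T1).

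For (T4), let $\tau,\tau'$ be as in that condition, inside a subspace $P\subset\Lambda_{\mathbb R}$ of signature $(1,k)$. The orthogonal complement $P^\perp$ has positive index $2p-2$. So $P^\perp_{\mathbb C}$ contains a positive isotropic subspace $H$ of dimension $p-1$. Define $F$ by
$$F^2=\mathbb C\delta'\oplus H,\qquad F^1=(F^2)^\perp.$$
For $\mu\in P$, we have $N_\mu H=0$ and $N_\mu\delta'=\mu\in F^1$, so $N_\mu$ is horizontal at $F$. By (T2), all vectors of $\tau^\circ$ and $\tau'^\circ$ have positive square. By (4), both cones generate nilpotent orbits with $F$. They are therefore linked, and so equal.

This contradicts Proposition 7.

The lifted period image is unchanged by connected finite étale covers, and the monodromy group keeps finite index. So Steps 1 and 2 prove the theorem for $\mathcal U_d$. They also prove it for any family whose monodromy has finite index in $O(V)$ and whose lifted period image is rich.

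**Step 3: families of dimension $n\ge3$.** Let $\mathcal U'\to\mathcal U_d$ be a connected finite étale cover with neat monodromy group $\Gamma'$. Let $\hat{\mathcal U}'$ be a projective simple normal crossing compactification. Consider the finitely many cones $\kappa=g\kappa_j$, where $g$ runs over representatives of $(\mathsf E\cap\Gamma')\backslash\mathsf E$.

Let $\lambda\in\kappa^\circ$ be rational. Apply Lemma 3(b) to the compact image given by Theorem A for $\mathcal U'$, and then use (2). This yields a point $s\in\hat{\mathcal U}'$ and a local branch with
$$\lambda\in\sigma_s^\circ,\qquad gF_0\in Z_s.$$
In particular $\kappa$ and $\sigma_s$ are linked. By (Q4), only finitely many cones $\kappa\cap\sigma_s$ arise. So finitely many choices of $s$ and branch suffice to cover the rational points of $\kappa^\circ$ by the sets $(\kappa\cap\sigma_s)^\circ$.

For each choice, subdivide $\kappa\cap\sigma_s$ by joining its proper faces to a rational interior vector. The resulting cones are simplicial of dimension at most three. Under (1), lift the interior vector to $\mathbb Q^I_{>0}$ and the other generators to $\mathbb Q^I_{\ge0}$. We obtain finitely many cones in $\mathbb R^I_{\ge0}$ of dimension at most three. Every rational point of $(\kappa\cap\sigma_s)^\circ$ is the image of a point of $\mathbb Q^I_{>0}$ in one of them.

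Take a smooth projective toroidal modification $\tilde{\mathcal U}\to\hat{\mathcal U}'$ whose cone complex subdivides all these lifted cones [KKMS]. Each cone of the complex that lies in a lifted cone and meets $\mathbb R^I_{>0}$ gives a stratum of codimension at most three. This stratum maps onto the stratum of $s$. Mark one of its points over $s$. There are finitely many marked points, all on the boundary.

Let $\bar T\subset\tilde{\mathcal U}$ be a general $n$-dimensional complete intersection of large degree through the marked points, and put $T=\bar T\cap\mathcal U'$. The linear system used embeds $\mathcal U'$. So $T$ is smooth and connected, and $\pi_1(T)\to\pi_1(\mathcal U')$ is onto by the quasi-projective Lefschetz theorem [GM]. Thus $T$ has monodromy group $\Gamma'$, and its lifted period image $\Omega_T$ is $\Gamma'$-stable and includes all local branches.

Since $n\ge3$, the variety $\bar T$ is smooth and transverse to the stratum at each marked point. It therefore contains discs through that point with any prescribed positive orders of contact with the boundary components. For each rational $\lambda\in\kappa^\circ$, one of these discs has a nilpotent orbit
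$$(\mathbb R_{\ge0}\lambda,Y)\preceq(\sigma_s,Z_s).$$
All points of $Z_s$ induce the same Hodge structure on $\mathrm{gr}_2^W$ as $gF_0$. Translating by $\mathsf E\cap\Gamma'$, we conclude that $\Omega_T$ is rich. By Step 2, $S=T$ has the property in Theorem B. ∎
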